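# Thermalization at arbitrary coupling: the spin-boson model and interacting quantum lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quantum systems coupled linearly to thermal Bose fields, under the exact Hamiltonian dynamics and with no smallness assumption on the coupling. We prove that a lattice of $N$ weakly interacting sites, each coupled with arbitrary fixed strength to its own reservoirs, reaches its steady state in trace norm in time $O(\log N)$. On the way we prove return to equilibrium for the spin-boson model at every coupling and every nonzero tunnelling amplitude. We also prove exponential convergence to a unique steady state for finite systems between reservoirs at arbitrary positive temperatures. The rates come from the real-time expansion and unitarity cancellation of De Roeck and Kupiainen, which we apply without a Markov approximation.

## 1. Introduction

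### 1.1 Previous results

**Many-body systems.** Logarithmic mixing times are known for many Lindblad evolutions; see [14] and its references. Much less is known for the Hamiltonian system–reservoir dynamics that Lindblad equations approximate.

The closest result we know is due to Slezak, Scandi, Stilck França, Alhambra and Rouzé [15]. It covers $N$-site local Hamiltonians at high temperature and weak perturbations of product Hamiltonians. It gives thermalization to accuracy $\eta$ in time $\tilde O(N^7\eta^{-2})$, at a coupling $\tilde O(N^{-3}\eta)$ that vanishes as the system grows. We ask what happens at fixed coupling.

**Finite systems.** Beyond weak coupling, the question has been open even for one spin.

- Return to equilibrium at weak coupling is due to Jakšić and Pillet [10], with extensions in [2, 4, 8].
- Nonequilibrium steady states at weak coupling were constructed in [12]. De Roeck and Kupiainen [6] treat both situations assuming only integrable reservoir correlations and a Fermi golden rule condition.
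- Könenberg, Merkli and Song [11] allow any coupling in the spin-boson model. They need a small tunnelling amplitude and an infrared condition that excludes Ohmic reservoirs.
- Møller [13] develops Mourre theory at all couplings. He lists uniqueness of the invariant normal state, ergodicity and mixing among the problems for fully coupled systems [13, §1.5].

### 1.2 The model

Reservoir $a\in\{1,\dots,m\}$ has an inverse temperature $\beta_a\in(0,\infty)$ and an odd spectral density $J_a$. Throughout we assume

$$J_a \text{ is continuous and strictly positive on }(0,\infty),\qquad \int_0^\infty(1+\omega^{-1})J_a(\omega)\,d\omega<\infty .$$

The coupling constant is absorbed into $J_a$, whose size is unrestricted. Put

$$S_a(\omega)=\frac{J_a(\omega)}{1-e^{-\beta_a\omega}},\qquad g_{a,t}(\omega)=e^{i\omega t}\sqrt{S_a(\omega)}\,e_a\in L^2(\mathbb R;\mathbb C^m).$$

Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R;\mathbb C^m)$, with vacuum $\Omega$, fields $\varphi(f)=a(f)+a^*(f)$, and generator $L_R=d\Gamma(\omega)$. The fields $\varphi_a(t)=\varphi(g_{a,t})$ have correlations

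$$\langle\Omega,\varphi_a(t)\varphi_a(0)\Omega\rangle=C_a(t)=\int e^{-i\omega t}S_a(\omega)\,d\omega .$$

They generate the Araki–Woods factor $M_R$ [1, 10]. If all $\beta_a=\beta$, then $\Omega$ defines a $\beta$-KMS state on it.

The system is a von Neumann factor $M_S$ with dynamics $\tau^S_t=\operatorname{Ad}e^{itH}$ and self-adjoint elements $D_a$, normalized so that $\|D_a\|\le1$. Set

$$M=M_S\bar\otimes M_R,\qquad L_0=H+L_R,\qquad V=\sum_aD_a\otimes\varphi_a(0),\qquad L=L_0+V,$$

and write $\tau^0_t=\operatorname{Ad}e^{itL_0}$ and $\tau_t=\operatorname{Ad}e^{itL}$.

We use the following standard facts [5, §§3, 5].

- $L$ is essentially self-adjoint on the finite-particle vectors in the domain of $L_0$. Its Dyson series converges on finite-particle vectors, and $\tau_t(M)=M$.
- If all $\beta_a=\beta$ and $\tau^S$ has a faithful normal $\beta$-KMS state, then $\tau$ has a faithful normal $\beta$-KMS state $\mu$.

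The self-adjointness and domain hypotheses of [5] hold because $L_0$ conserves the particle number $n$, while $V$ changes it by one and is $O(\sqrt{n+1})$.

The system is *finite* if $M_S=M_d(\mathbb C)$ acts on $\mathbb C^d$. A finite system is *irreducible* if only scalars commute with all of $H,D_1,\dots,D_m$. Otherwise a nontrivial projection is conserved, so irreducibility is necessary for thermalization.

### 1.3 Results

**Theorem 1 (return to equilibrium at every coupling).** *Let all $\beta_a=\beta$, and let $\tau^S$ have a faithful normal $\beta$-KMS state. Suppose that the operators $\tau^S_t(D_a)$ generate $M_S$. Then the generator $L_\beta$ of $\tau$ in the GNS representation of $\mu$ has a simple eigenvalue $0$ and otherwise purely absolutely continuous spectrum. In particular,*

$$\lim_{t\to\infty}\psi(\tau_t(X))=\mu(X)$$

*for every normal state $\psi$ and every $X\in M$. For a finite system, the generation hypothesis is equivalent to irreducibility.*

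Two examples follow.

1. *The spin-boson model.* Take $H=h\sigma^z+\Delta\sigma^x$ with $\Delta\ne0$, $D=\sigma^z$, and $J(\omega)=\lambda^2\omega^se^{-\omega/\omega_c}$ for $\omega>0$. The theorem applies for all $\lambda\neq0$, $s>0$ and $0<\beta<\infty$. This includes Ohmic and sub-Ohmic reservoirs.
2. *An infinite interacting chain.* Take the half-infinite XYZ chain with arbitrary bounded couplings and fields, in which every bond has nonzero $xx$ and $yy$ couplings. Couple only its first spin, through $D_1=\sigma_1^x$ and $D_2=\sigma_1^y$. Then the whole chain returns to equilibrium.

For rates we assume in addition:

**(A)** Each $J_a$ extends analytically to a strip $|\operatorname{Im}\omega|<\gamma_0$, and $\sup_{|y|<\gamma_0}\int|J_a(x+iy)|\,dx<\infty$.

Examples are $\lambda^2\omega^{2n+1}e^{-\omega^2/\omega_c^2}$ for $n\ge0$, and the Brownian-oscillator density $\lambda^2\omega/((\omega^2-\omega_0^2)^2+\Gamma^2\omega^2)$. By a contour shift, (A) makes $C_a$ decay exponentially at every positive temperature.

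For a finite system, write $e^{t\mathcal L}\varrho=e^{-itL}\varrho\, e^{itL}$ and

$$\rho(t)=\operatorname{tr}_{\mathcal F}e^{t\mathcal L}\big(\rho\otimes|\Omega\rangle\langle\Omega|\big).$$

**Theorem 2 (steady states at every coupling).** *Consider an irreducible finite system satisfying (A), with arbitrary $\beta_1,\dots,\beta_m$. There are a density matrix $\rho_\infty$ and constants $C,g>0$ such that*

$$\|\rho(t)-\rho_\infty\|_1\le Ce^{-gt}$$

*for every initial density matrix $\rho$. The reduced state also converges to $\rho_\infty$ from every normal initial state on $M$.*

Now fix an integer $k$ and a finite list of systems as in Theorem 2. On each site $i$ of a finite set $\Lambda$, place a system from the list, with its own independent reservoirs. Couple the sites by

$$H_\Lambda=\sum_iH_i+\sum_{Z\subset\Lambda,\ |Z|\le k}U_Z,\qquad \epsilon:=\max_i\sum_{Z\ni i}\|U_Z\|,$$

where $U_Z=U_Z^*$ acts on the sites in $Z$. We assume no geometry and no commutativity.

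**Theorem 3 (rapid thermalization at fixed coupling).** *There are $\epsilon_0,C,c>0$, depending only on $k$ and the list, with the following property. If $\epsilon\le\epsilon_0$, there is a state $\rho_\infty$ of the lattice such that, for every initial state $\rho$ and every $A\subset\Lambda$, the marginals on $A$ satisfy*

$$\|\rho(t)_A-(\rho_\infty)_A\|_1\le C|A|e^{-ct}.$$

*In particular, the mixing time to accuracy $\eta$ is $O(\log(|\Lambda|/\eta))$. If all temperatures agree, $\rho_\infty$ is the restriction to the lattice of the coupled KMS state.*

The constants in Theorems 2 and 3 are not explicit. In Theorem 3 the interaction between sites must be small, while the coupling to the reservoirs is arbitrary. Unlike the weak-coupling results, ours require $J_a$ to be positive at all positive frequencies.

### 1.4 Method

De Roeck and Kupiainen [6] organize the dynamics by the reservoir correlations that join different time blocks. By conservation of probability, each cluster of such correlations ends in a traceless operator, which the subsequent dynamics damps. Their damping and their small parameter both come from weak coupling.

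We keep this cancellation and sum the correlations inside each block exactly. Qualitative loss of memory then implies exponential loss of memory (§3), and the estimate survives interactions between many sites (§5).

The qualitative input is proved in §2 and §4. Section 2 combines asymptotic fields, which go back to Høegh-Krohn [9], with the KMS condition. Section 4 is a Doeblin argument, in the spirit of the control methods for classical chains [7]. The transfer operator of §3 is a continuum form of the hierarchy of Tanimura and Kubo [16].

## 2. Proof of Theorem 1

Let $\Omega_\beta$ be the GNS vector of $\mu$, so that $e^{itL_\beta}X\Omega_\beta=\tau_t(X)\Omega_\beta$. For an entire analytic element $A$, the KMS condition reads $\mu(AX)=\mu(X\tau_{i\beta}(A))$.

### Step 1. Asymptotic fields

Let $\mathcal U$ be the space of functions $u:\mathbb R\to\mathbb R^m$ of the form $u(t)=\int e^{-i\omega t}\hat u(\omega)d\omega$ with $\hat u\in C_c^\infty(\mathbb R\setminus\{0\})$. It is dense in $\{u\in L^1:\int u=0\}$. We write $|u|=\sum_a|u_a|$.

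For $u\in\mathcal U$ put

$$W_u=e^{i\varphi(f_u)},\qquad (f_u)_a=-i\sqrt{S_a}\,\hat u_a/J_a .$$

The closed real span of the $g_{a,t}$ consists of the vectors $(\sqrt{S_a}p_a)_a\in L^2$ with $p_a(-\omega)=\overline{p_a(\omega)}$. The $f_u$ form a dense subspace of it, so the $W_u$ generate $M_R$. Since $S_a(\omega)-S_a(-\omega)=J_a(\omega)$,

$$W_u^*\varphi_a(t)W_u=\varphi_a(t)-2\operatorname{Im}\langle g_{a,t},f_u\rangle=\varphi_a(t)+u_a(t).\tag{1}$$

Let $M_0$ be the span of the operators $B\otimes W_u$ with $B\in M_S$. It is a weakly dense $*$-subalgebra of $M$. The Weyl relations give

$$\|[\tau^0_t(W_u),W_{u'}]\|\le2|\langle e^{it\omega}f_u,f_{u'}\rangle|.\tag{2}$$

The right side is in $L^2(dt)$ by Plancherel, since $f_u$ and $f_{u'}$ are bounded with compact support.

For $u\in L^1$, let $E_u(t,s)$ be the unitary solution of

$$\partial_tE_u(t,s)=i\sum_au_a(t)\tau_t(D_a)E_u(t,s),\qquad E_u(s,s)=1 .$$

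It has norm limits as $t$ or $s$ tends to $\pm\infty$, and $\|E_u(t,s)-E_{u'}(t,s)\|\le\|u-u'\|_1$.

By (1), conjugating the interaction-picture propagator by $W_u$ adds a bounded classical drive. Duhamel's formula therefore gives $\tau_t\tau^0_{-t}(W_u)=E_u(t,0)W_u$. Hence the norm limits

$$W_u^\pm=\lim_{t\to\pm\infty}\tau_t\tau^0_{-t}(W_u)=E_u(\pm\infty,0)W_u\tag{3}$$

exist, and $\tau_s(W_u^\pm)=W^\pm_{u(\cdot-s)}$. Moreover, for $Y\in M_0$,

$$\|[W_u^+,\tau_t(Y)]\|\le\|[\tau^0_{-t}(W_u),Y]\|+2\|Y\|\int_t^\infty|u|,$$

$$\|[W_u^+,\tau_t(W_{u'}^+)]\|=\|[W_u,\tau^0_t(W_{u'})]\|.\tag{4}$$

By (2), both functions of $t$ are in $L^2(0,\infty)$. The same holds for $W^-$ on $(-\infty,0)$.

Let $N$ be the $\tau$-invariant von Neumann algebra generated by all $W_u^+$ and $W_u^-$. Let $\mathcal G$ be the set of operators $\int k(s)\tau_s(W_u^\pm)ds$, where $k$ is a Gaussian density. Its elements are entire. The set $\mathcal G$ is invariant under $\tau$ and adjoints, and it generates $N$.

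### Step 2. Absolutely continuous vectors

*Claim.* If $A\in\mathcal G$, $Y\in M_0$ and $Z=AY-Y\tau_{i\beta}(A)$, then $Z\Omega_\beta$ lies in the absolutely continuous subspace of $L_\beta$.

The KMS condition gives $\mu(\tau_{i\beta}(A)^*X)=\mu(XA^*)$. Therefore

$$\mu(Z^*X)=\mu(Y^*[A^*,X])\qquad(X\in M).\tag{5}$$

Taking $X=\tau_t(Z)$,

$$|\langle Z\Omega_\beta,e^{itL_\beta}Z\Omega_\beta\rangle|\le\|Y\|\,\|[A^*,\tau_t(Z)]\| .$$

By (4), the right side is square integrable on one half-line. Gaussian smearing preserves this property: translating a bounded function in $L^2(0,\infty)$ by $s$ gives a function of norm $O(1+|s|^{1/2})$ there.

The left side is even in $t$, so it is square integrable on all of $\mathbb R$. The spectral measure of $Z\Omega_\beta$ thus has an $L^2$ density. This proves the claim.

Now let $z\in M$ be $\tau$-invariant. Then $z\Omega_\beta\in\ker L_\beta$ is orthogonal to $Z\Omega_\beta$. By (5), $\mu(Y^*[A^*,z])=0$ for all $Y\in M_0$. Since $\mu$ is faithful, $[A^*,z]=0$. Thus

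$$\text{every }\tau\text{-invariant element of }M\text{ commutes with }N.\tag{6}$$

### Step 3. $N=M$

By (3), $E_u(\infty,-\infty)=W_u^+(W_u^-)^*\in N$ for $u\in\mathcal U$. By density, $E_u(\infty,-\infty)\in N$ for every $u\in L^1$ with $\int u=0$.

Let $u$ consist of short pulses, and let their widths tend to zero. Strong continuity of $t\mapsto\tau_t(D_a)$ shows that $N$ contains

$$e^{i\theta\tau_t(D_a)}e^{-i\theta D_a}\quad(t>0),\qquad e^{i\theta D_a}e^{i\theta'D_b}e^{-i\theta D_a}e^{-i\theta'D_b}.$$

Differentiating at $\theta=\theta'=0$ gives $\tau_t(D_a)-D_a\in N$ and $[D_a,D_b]\in N$.

Let $z_a$ be a weak limit point of $T^{-1}\int_0^T\tau_t(D_a)dt$ as $T\to\infty$. It is self-adjoint and $\tau$-invariant, and $n_a=D_a-z_a\in N$. By (6),

$$[z_a,z_b]=[D_a,D_b]-[n_a,n_b]\in N .$$

By (6) again, this commutator commutes with $z_a$. Hence $e^{isz_a}z_be^{-isz_a}=z_b+is[z_a,z_b]$. The left side is bounded in $s$, so $[z_a,z_b]=0$.

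The $z_a$ are therefore central in the $\tau$-invariant von Neumann algebra $\tilde N$ generated by $N$ and the $z_a$.

The algebra $\tilde N$ contains every $\tau_t(D_a)$, hence every $E_u(\infty,0)$, hence $M_R$ by (3). So it contains $e^{isV}$. Trotter's formula

$$e^{itL_0}=\operatorname*{s-lim}_{n\to\infty}\big(e^{itL/n}e^{-itV/n}\big)^n$$

shows that $\tilde N$ is also $\tau^0$-invariant. It thus contains every $\tau^S_t(D_a)$, and so $\tilde N=M$. Since $M$ is a factor, the $z_a$ are scalars. Hence $N=M$.

### Step 4. Conclusion

By (6), every $\tau$-invariant element is now central, hence scalar. The mean ergodic theorem gives $\ker L_\beta=\mathbb C\Omega_\beta$.

Let $\Phi$ be orthogonal to the absolutely continuous subspace. By Step 2,

$$\langle\Phi,AY\Omega_\beta\rangle=\langle\Phi,Y\tau_{i\beta}(A)\Omega_\beta\rangle$$

for $A\in\mathcal G$ and $Y\in M_0$. By normality this extends to all $Y\in M$. By iteration it then extends to all $A$ in the algebra generated by $\mathcal G$, which is weakly dense in $M$.

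Take $Y=1$ and replace $A$ by $\tau_t(A)$. If $P$ is the spectral resolution of $L_\beta$, the finite measure $(1-e^{-\beta\lambda})\langle\Phi,P(d\lambda)A\Omega_\beta\rangle$ has zero Fourier transform. So $P(\mathbb R\setminus\{0\})\Phi$ is orthogonal to a dense set, and $\Phi\in\mathbb C\Omega_\beta$. This proves the spectral statement.

For $B$ in the commutant of $M$, the Riemann–Lebesgue lemma gives

$$\langle B\Omega_\beta,\tau_t(X)B\Omega_\beta\rangle=\langle B^*B\Omega_\beta,e^{itL_\beta}X\Omega_\beta\rangle\to\|B\Omega_\beta\|^2\mu(X).$$

Such vector states are norm dense in the normal states, so return to equilibrium follows.

For a finite system, let $\mathcal A$ be the unital algebra generated by the $\tau^S_t(D_a)$. The derivation $[H,\cdot]$ of $\mathcal A$ is inner, so $H=H'+H''$ with $H'\in\mathcal A$ and $H''\in\mathcal A'$. The operator $H''$ commutes with $H$ and all $D_a$. If the system is irreducible, $H''$ is scalar, so $H\in\mathcal A$ and $\mathcal A=M_d$. The converse is immediate. ∎

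In Example 2 the KMS state of the chain is unique [3, §6.2], so it generates a factor. The generation hypothesis follows by induction on $n$. Modulo operators on the sites $\le n$, the commutator $[H,\sigma_n^z]$ is a combination of $\sigma_n^y\sigma^x_{n+1}$ and $\sigma_n^x\sigma^y_{n+1}$ with nonzero coefficients. Together with the matrices on site $n$, it generates site $n+1$.

## 3. The real-time expansion at arbitrary coupling

From now on systems are finite and (A) holds. Fix any $\kappa,\gamma>0$ such that

$$2|C_a(v)|\le h(v):=\kappa e^{-\gamma v}\quad(v\ge0),\qquad\text{and put}\quad w(v)=2\int_v^\infty h .$$

Note that $h(v+r)=w(v)\frac\gamma2e^{-\gamma r}$.

### 3.1 Diagrams and unitarity

An *insertion* is a linear map $\Phi$ on $M_d$. Let $|\Phi|$ be the infimum of $\sum_j\|A_j\|\|B_j\|$ over representations $\Phi\sigma=\sum_jA_j\sigma B_j$.

Define $G_t[\Phi_1@r_1,\dots,\Phi_n@r_n]\sigma$ as follows. Start from $\sigma\otimes|\Omega\rangle\langle\Omega|$, evolve exactly over $[0,t]$, apply $\Phi_j$ at time $r_j$, and finally trace out $\mathcal F$. Unitarity gives two rules.

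- **(U1)** $\|G_t[\Phi_1@r_1,\dots]\sigma\|_1\le\|\sigma\|_1\prod_j|\Phi_j|$.
- **(U2)** If the latest insertion is a commutator, the result is traceless.

Rule (U2) is the cancellation of [6, §2.3].

The Dyson series and Wick's theorem express $G_t$ as an absolutely convergent sum over finite sets of *lines*. A line has a label $\ell=(a,\pm)$, an opening time $r$ and a closing time $r'>r$. It inserts $P_\ell$ at $r$ and $Q_\ell$ at $r'$, and it carries the weight $c_\ell(r'-r)$, where

$$P_{a,+}\sigma=D_a\sigma,\quad P_{a,-}\sigma=\sigma D_a,\quad Q_{a,\pm}\sigma=[D_a,\sigma],\quad c_{a,+}=-C_a,\quad c_{a,-}=\overline{C_a}.$$

Between insertions the matrix evolves with $-i[H,\cdot]$.

The closing vertex is a commutator for the following reason. A Wick contraction depends on whether its earlier field acts from the left or the right, but not on the side of its later field. We have $|P_\ell|\le1$, $|Q_\ell|\le2$ and $|c_\ell|\le h/2$.

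### 3.2 Cutting the time axis

A *configuration* $x=\{(\ell_1,v_1),\dots,(\ell_n,v_n)\}$ records the labels and the ages $v_j\ge0$ of the lines open at a given time. Put

$$w(x)=\prod_jw(v_j),\qquad \int dx=\sum_{n\ge0}\frac1{n!}\sum_{\ell_1,\dots,\ell_n}\int_{[0,\infty)^n} dv,\qquad K=\int w(x)\,dx=e^{2m\int_0^\infty w}.$$

An *extended state* is an $M_d$-valued measure $\nu$ on configurations with $\|\nu\|=\int w(x)\|\nu(dx)\|_1<\infty$. Define $\operatorname{Tr}\nu=\operatorname{tr}\nu(\{\emptyset\})$.

Let $T_t$ sum over all ways to open and close lines during $[0,t]$, recording the lines open at the end. Splitting a diagram at an intermediate time gives $T_{t+s}=T_tT_s$. Resumming the lines that have both ends in $[0,t]$ gives

$$T_t(\sigma\delta_x)=\sum_{I\subset\{1,\dots,n\}}\int_{[0,t]^I}dr\prod_{j\in I}c_{\ell_j}(v_j+r_j)\int_{y<t}dy\;G_t[I,r,y]\sigma\;\delta_{y\cup x'} .\tag{7}$$

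Here $y<t$ means that all ages in $y$ are less than $t$, and $x'=\{(\ell_j,v_j+t):j\notin I\}$. The map $G_t[I,r,y]$ has the insertions $Q_{\ell_j}@r_j$ for $j\in I$ and $P_\ell@(t-v)$ for $(\ell,v)\in y$. In particular,

$$\rho(t)=\big(T_t(\rho\delta_\emptyset)\big)(\{\emptyset\}).\tag{8}$$

A *test* is a functional

$$F(\varrho)=\operatorname{tr}\big(\Phi_ne^{s_{n-1}\mathcal L}\cdots e^{s_1\mathcal L}\Phi_1\varrho\big),\qquad s_j\ge0,\quad|\Phi_j|\le1 .$$

Put $F_t(\varrho)=F(e^{t\mathcal L}\varrho)$. Then $F_t(\varrho)=\operatorname{tr}(\varrho\,\tau_t(X))$ for some $X\in M$ with $\|X\|\le1$.

We say that the system *loses memory* if $F_t(\varrho)\to0$ for every test and every traceless trace-class operator $\varrho$ on $\mathbb C^d\otimes\mathcal F$. By Theorem 1, an irreducible system with equal temperatures loses memory.

**Lemma 4.**

*(a) $\|T_t\|\le K$ and $\operatorname{Tr}T_t\nu=\operatorname{Tr}\nu$.*

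*(b) If the system loses memory, there is a function $\theta(t)\to0$ such that $\|T_t\nu\|\le\theta(t)\|\nu\|$ whenever $\operatorname{Tr}\nu=0$.*

*Both statements hold, with the same $K$ and $\theta$, if the factors $c_{\ell_j}(v_j+r_j)$ in (7) are replaced by any measurable weights bounded by $h(v_j+r_j)/2$. Part (a) uses no property of $G_t$ other than (U1) and (U2).*

*Proof.* Put $q=e^{-\gamma t}$ and apply (U1) in (7). An initial line of age $v$ contributes at most $w(v)(1-q)/2$ if it closes, and $w(v)q$ if it stays open. The integral over $y$ contributes at most $K$. This gives $\|T_t\|\le K$.

If $x\ne\emptyset$, a term can end in the empty configuration only if its latest insertion is a commutator. By (U2) such a term is traceless. This proves (a).

For (b), take $q\le\frac12$ and $\|\sigma\|_1\le1$, with $\operatorname{tr}\sigma=0$ if $x=\emptyset$. The terms of (7) in which some initial line stays open have total norm at most

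$$Kw(x)\Big[\Big(\tfrac{1+q}2\Big)^n-\Big(\tfrac{1-q}2\Big)^n\Big]\le Kw(x)\,nq\,(3/4)^{n-1}\le2Kq\,w(x).\tag{9}$$

The term $I=\{1,\dots,n\}$ has norm at most $w(x)\theta_n(t)$, where

$$\theta_n(t)=\max_{\ell_1,\dots,\ell_n}\int_{[0,t]^n}dr\prod_j\frac\gamma4e^{-\gamma r_j}\int_{y<t}dy\,w(y)\,\|G_t[I,r,y]\|_{1\to1}.$$

For $n=0$, the last norm is taken on traceless matrices. By (U1), $\theta_n(t)\le K2^{-n}$.

Fix $r$ and $y$. For large $t$, all the closings $Q_{\ell_j}$ precede all the openings in $y$. Just after the last closing, the joint system–reservoir operator is traceless and does not depend on $t$. The openings lie at fixed distances from the final time.

So each matrix entry of $G_t[I,r,y]\sigma$ is a fixed test, applied at a time tending to infinity to a fixed traceless operator. It therefore tends to zero. By (U1) and dominated convergence, $\theta_n(t)\to0$ for each $n$.

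Hence $\theta(t)=2Ke^{-\gamma t}+\sup_n\theta_n(t)$ tends to zero. Integrating against $\nu$ proves (b). For $q>\frac12$ take $\theta(t)=K$. ∎

The subspace $\ker\operatorname{Tr}$ is invariant and $T_t$ is a bounded semigroup. Thus loss of memory implies that, for some $C<\infty$ and $g>0$,

$$\|T_t\nu\|\le Ce^{-gt}\|\nu\|\qquad\text{whenever }\operatorname{Tr}\nu=0.\tag{10}$$

## 4. Unequal temperatures: proof of Theorem 2

We prove loss of memory in two steps. First, classical noise can heat all reservoirs to a common temperature for a long time, after which the system has nearly forgotten its past. Second, an approximation of this heated preparation already occurs, with positive probability, in the undisturbed reservoirs.

For an operator $X$ on $\mathcal F$, write $X^s=e^{isL_R}Xe^{-isL_R}$. Let $\mathcal D$ be the span of the vectors

$$\xi\otimes\varphi_{a_1}(-v_1)\cdots\varphi_{a_n}(-v_n)\Omega,\qquad \xi\in\mathbb C^d,\quad v_j\ge0 .$$

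This space is dense. Indeed, $t\mapsto\langle f,g_{a,t}\rangle$ is analytic in $0<\operatorname{Im}t<\beta_a/2$ and continuous up to the boundary. If it vanishes for $t\le0$, it vanishes identically, and then $f_a=0$.

**Lemma 5.** *For every $\eta>0$ there are finitely many Weyl operators $W_j$ on $\mathcal F$ and probabilities $q_j$ such that*

$$\limsup_{s\to\infty}\ \limsup_{t\to\infty}\Big|\sum_jq_jF_t\big(W_j^s(\varrho-\varrho')W_j^{s*}\big)\Big|\le\eta$$

*for every test $F$ and all pure states $\varrho,\varrho'$ given by unit vectors in $\mathcal D$.*

*Proof.* **The noise.** Let $\beta_*=\min_a\beta_a$. Call the system with the same $J_a$ and all inverse temperatures equal to $\beta_*$ the *hot* system. Its spectral functions exceed the $S_a$ by

$$R_a(\omega)=\tfrac12J_a(\omega)\big(\coth(\beta_*\omega/2)-\coth(\beta_a\omega/2)\big).$$

This function is even, nonnegative and analytic in a strip. It is therefore the spectral density of a real stationary Gaussian process $\xi_a$ with exponentially decaying covariance. Take these processes independent.

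Given $T>0$, choose a smooth $\chi:\mathbb R\to[0,1]$ that is supported in $[0,T+2]$, equals $1$ on $[1,T+1]$, and satisfies $|\chi'|\le2$. Define a random drive $u$ as follows.

- If $S_a(0)>0$, put $u_a=\chi\xi_a$.
- If $S_a(0)=0$, then $J_a=O(\omega^3)$ and $R_a/\omega^2$ is analytic. So $\xi_a=\zeta_a'$, where $\zeta_a$ is stationary Gaussian with spectral density $R_a/\omega^2$. Put $u_a=(\chi\zeta_a)'$, so that $\int u_a=0$.

Add $\sum_au_a(t-s)D_a$ to the Hamiltonian and average over $u$. The only effect on the diagrams is to add the covariance of the drive to $C_a$ and $\overline{C_a}$ in the line weights. Rules (U1) and (U2) hold for the averaged driven evolution.

The new weights decay exponentially, uniformly in $T$ and $s$. Choose $h$ so that $h/2$ bounds them, as well as the original and the hot weights. Lines with both ends in $[s+1,s+T+1]$ have exactly the hot weights. Let $\theta_*$ be the function given by Lemma 4(b) for the hot system.

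**The estimate.** By Wick's theorem, $\varrho$ acts on the future like an extended state $\nu$ that is a finite sum of point masses. Each field $\varphi_a(-v)$ is either contracted with another initial field or opens a line of age $v$.

On configurations $y<s$, the density of $T_s\nu$ is the exact reduced evolution of $\varrho$ with the openings in $y$ inserted. It has trace norm at most $1$. The rest of $T_s\nu$ tends to zero in norm as $s\to\infty$, by (9). Hence the extended state of $\varrho-\varrho'$ at time $s$ has $\operatorname{Tr}=0$ and norm at most $2K+o(1)$.

By Lemma 4, propagation through $[s,s+1]$ multiplies the norm by at most $K$. Propagation through $[s+1,s+T+1]$ multiplies it by at most $\theta_*(T)$. In the subsequent evolution and test, closing the lines of a configuration $x$ costs at most $w(x)$, by (U1).

So for all large $t$, the averaged test is bounded by $(2K+o(1))K\theta_*(T)$. Fix $T$ with $2K^2\theta_*(T)\le\eta/2$.

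**Implementation by Weyl operators.** Let $\tilde u$ be a real drive such that $\hat{\tilde u}_a$ is smooth and compactly supported in $\{S_a>0\}$. The Weyl operator $W=e^{i\varphi(f)}$ with $f_a=-\frac i2\hat{\tilde u}_a/\sqrt{S_a}$ satisfies $W^*\varphi_a(t)W=\varphi_a(t)+\tilde u_a(t)$. Thus conjugating the initial state by $W^s$ is the same as driving with $\tilde u(\cdot-s)$.

Such components $\tilde u_a$ are dense in $L^1$ if $S_a(0)>0$. Otherwise they are dense in the functions of integral zero. We can therefore choose a random drive $\tilde u$ taking finitely many such values, with $\mathbb E\|u-\tilde u\|_1\le\eta/8$.

By Duhamel's formula, replacing $u$ by $\tilde u$ changes the test on $\varrho-\varrho'$ by at most $4\|u-\tilde u\|_1$, uniformly in $s$ and $t$. This proves the lemma. ∎

**Lemma 6.** *The system loses memory.*

*Proof.* Fix a test and put $n(\varrho)=\limsup_{t\to\infty}|F_t(\varrho)|$. This is a seminorm bounded by the trace norm. Let $\delta$ be the supremum of $n(\varrho-\varrho')$ over all pairs of density matrices on $\mathbb C^d\otimes\mathcal F$. By convexity and continuity, the supremum may be taken over pure states from $\mathcal D$. We must show that $\delta=0$.

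The vectors $\tilde g_{a,t}(\omega)=e^{i\omega t}\sqrt{S_a(-\omega)}\,e_a$ have real inner products with all $g_{b,t'}$. So the Weyl operators over their real span commute with $M$. The complex span of the $\tilde g_{a,t}$ is dense, so $\Omega$ is cyclic for these Weyl operators.

Fix $\eta>0$ and take $W_j,q_j$ from Lemma 5. Choose finite linear combinations $B_j$ of the Weyl operators just described, with

$$\|B_j\Omega\|=1,\qquad\|(B_j-W_j)\Omega\|\le\eta .$$

Put $Y=\sum_jq_jB_j^*B_j$, and choose $p\in(0,\frac12]$ with $pY\le1$. The number $p$ does not depend on any initial state.

Let $\varrho=|\Psi\rangle\langle\Psi|$ with $\Psi\in\mathcal D$ a unit vector. Since $B_j^s$ and $Y^s$ commute with $M$, we have, as functionals on $M$,

$$\varrho=p\sum_jq_jB_j^s\varrho B_j^{s*}+(1-pY^s)^{1/2}\varrho\,(1-pY^s)^{1/2}.$$

If $X$ is a finite combination of Weyl operators, then $X^s\to\langle\Omega,X\Omega\rangle1$ weakly, by the Riemann–Lebesgue lemma. Hence $\|B_j^s\Psi\|\to1$ and $\lim_s\|(B_j^s-W_j^s)\Psi\|\le\eta$. It follows that, on $M$,

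$$\varrho=p\sum_jq_jW_j^s\varrho W_j^{s*}+(1-p)\varrho_s+r_s,$$

where $\varrho_s$ is a density matrix and $\|r_s\|_1\le2p\eta+o(1)$.

Decompose $\varrho'$ in the same way, apply $n$, and let $s\to\infty$. By Lemma 5,

$$n(\varrho-\varrho')\le p\eta+(1-p)\delta+4p\eta .$$

Taking the supremum gives $\delta\le5\eta$. Since $\eta$ was arbitrary, $\delta=0$. ∎

*Proof of Theorem 2.* By Lemma 6, the bound (10) holds. Let $\nu_t=T_t(\rho\delta_\emptyset)$. Since $\operatorname{Tr}(\nu_s-\nu_0)=0$,

$$\|\nu_{t+s}-\nu_t\|=\|T_t(\nu_s-\nu_0)\|\le C(K+1)e^{-gt}.$$

Thus $\nu_t$ converges exponentially. By (10), its limit does not depend on $\rho$. Equation (8) gives the first assertion, and Lemma 6 gives the second. ∎

## 5. Interacting lattices: proof of Theorem 3

Choose $h,w,K$, and $C,g$ in (10), valid for every system in the list and with $g\le\gamma$. Below, constants $C$ depend only on the list and on $k$. Put $e_g(t)=e^{-gt}$, and let $*$ denote convolution on $[0,\infty)$. The symbol $\mathcal L$ now denotes the generator for the whole lattice with all its reservoirs.

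### Step 1. Histories and influences

A *history* is an operator obtained from $\sigma\otimes|\Omega\rangle\langle\Omega|$, where $\sigma$ is a lattice matrix with $\|\sigma\|_1\le1$, by finitely many of the following operations.

1. Evolve for a finite time with an arbitrary lattice Hamiltonian, with the reservoir couplings of any set of sites switched off.
2. Multiply on the left or the right by a lattice matrix of norm at most $1$.
3. *Reset* a site: trace out its reservoirs and replace them by the vacuum.

Every history has trace norm at most $1$, whatever the size of $\Lambda$. The diagram rules of §3.1 apply to histories. Each line belongs to one site and cannot cross a reset of that site.

Fix an observable $O$ supported in $A$, with $\|O\|\le1$. Define the influence of site $i$ by

$$I_i(t)=\sup_{\varrho,B}\big|\operatorname{tr}\big(Oe^{t\mathcal L}[B,\varrho]\big)\big|,\qquad I=\sum_{i\in\Lambda}I_i,$$

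where $\varrho$ ranges over histories and $B$ over matrices on site $i$ with $\|B\|\le1$. Each $I_i$ is lower semicontinuous and bounded by $2$. We will prove

$$I(t)\le C|A|e^{-gt/2}.\tag{11}$$

### Step 2. Open lines end in an influence

For a configuration $y=\{(\ell_j,v_j)\}_{j\le n}$ at site $i$, define

$$\langle y,\varrho\rangle_t=\int_{[0,t]^n}dr\prod_jc_{\ell_j}(v_j+r_j)\operatorname{tr}\big(O\varrho_{r}(t)\big).$$

Here $\varrho_r(t)$ is the full evolution of $\varrho$ over $[0,t]$ with the insertions $Q_{\ell_j}@r_j$. In particular, $\langle\emptyset,\varrho\rangle_t=\operatorname{tr}(Oe^{t\mathcal L}\varrho)$.

Let $\varrho$ be a history and $y\neq\emptyset$. Suppose line $j$ closes last. Its closing is a commutator at site $i$, and the operator just before it is a sum of $2^{n-1}$ histories. So the trace is bounded by $2^{n-1}I_i(t-r_j)$. Integrating over the other closing times and summing over $j$ gives

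$$|\langle y,\varrho\rangle_t|\le n2^{1-n}\tfrac\gamma4\,w(y)\,(e_g*I_i)(t)\le\gamma\,w(y)\,(e_g*I_i)(t).\tag{12}$$

Next, let a history $\varrho$ end at time $0$. For a configuration $x$ at site $i$, let $\varrho_x$ be the history obtained by adding the openings $P_\ell@(-v)$ for $(\ell,v)\in x$, and then resetting $i$ at time $0$. Set $\varrho_x=0$ if some opening falls before the start, before the last reset of $i$, or at a time when the coupling of $i$ is off.

Sorting the diagrams by the lines of site $i$ that cross time $0$ gives

$$\operatorname{tr}\big(Oe^{t\mathcal L}\varrho\big)=\int dx\,\langle x,\varrho_x\rangle_t.\tag{13}$$

### Step 3. Damping until the first interaction

Let $\mathcal L_i$ be the generator with all $U_Z$, $Z\ni i$, removed. Duhamel's formula gives

$$\big|\operatorname{tr}(Oe^{t\mathcal L}[B,\varrho])\big|\le\big|\operatorname{tr}(Oe^{t\mathcal L_i}[B,\varrho])\big|+\sum_{Z\ni i}\int_0^t\Big|\operatorname{tr}\Big(Oe^{(t-r)\mathcal L}\big[U_Z,e^{r\mathcal L_i}[B,\varrho]\big]\Big)\Big|\,dr.\tag{14}$$

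During $[0,r]$, site $i$ and its reservoirs are decoupled from everything else. Sort its lines by the configurations $x$ and $y$ open at times $0$ and $r$. Its diagrams within $[0,r]$ then sum to the single-site kernel $T_r(x,dy)$ defined by (7). Hence, for any insertion $\Phi$ on the lattice,

$$\operatorname{tr}\big(Oe^{(t-r)\mathcal L}\Phi\, e^{r\mathcal L_i}[B,\varrho]\big)=\int dx\int\big\langle y,\ \Phi\,T_r(x,dy)[B,\varrho_{x,r}]\big\rangle_{t-r}.\tag{15}$$

Here $\varrho_{x,r}$ is $\varrho_x$ evolved for time $r$ under $\mathcal L_i$, with $H_i$ and the reservoir coupling of $i$ also switched off. It is again a history.

For every single-site matrix $\sigma$, the extended state $[B,\sigma]\delta_x$ has $\operatorname{Tr}=0$, so (10) applies to it. Expand in matrix units $A_\alpha,B_\alpha$ of site $i$:

$$T_r(x,dy)[B,\sigma]=\sum_\alpha\lambda_\alpha(x,dy)\,A_\alpha\sigma B_\alpha .$$

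Since the site has fixed finite dimension, (10) and $\int w(x)dx\le K$ give

$$\int dx\sum_\alpha\int w(y)\,|\lambda_\alpha|(x,dy)\le Ce^{-gr}.\tag{16}$$

Each $\varrho'=A_\alpha\varrho_{x,r}B_\alpha$ is a history. We now bound the terms of (14).

*The first term.* Apply (15) with $r=t$ and $\Phi=\mathrm{id}$. Only $y=\emptyset$ contributes, so by (16) the term is at most $Ce^{-gt}$. If $i\notin A$, the term vanishes. In that case $O$ acts only on the decoupled remainder, and the partial trace of $[B,\varrho]$ over site $i$ is zero.

*Interaction terms with $y\ne\emptyset$.* By (12),

$$|\langle y,[U_Z,\varrho']\rangle_{t-r}|\le2\gamma\|U_Z\|\,w(y)\,(e_g*I_i)(t-r).$$

*Interaction terms with $y=\emptyset$.* Expand $U_Z$ in products $B_1\cdots B_n$ of matrix units on the $n\le k$ sites of $Z$. The coefficients have total modulus at most $C\|U_Z\|$. The identity

$$[B_1\cdots B_n,\varrho']=\sum_{j=1}^n[B_j,\ B_{j+1}\cdots B_n\,\varrho'\,B_1\cdots B_{j-1}]$$

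then gives

$$|\langle\emptyset,[U_Z,\varrho']\rangle_{t-r}|\le C\|U_Z\|\sum_{j\in Z}I_j(t-r).$$

Combining these bounds with (14)–(16),

$$I_i\le C\,\mathbf 1_{i\in A}\,e_g+C\sum_{Z\ni i}\|U_Z\|\;e_g*\Big(\sum_{j\in Z}I_j+e_g*I_i\Big).$$

Summing over $i$,

$$I\le C|A|e_g+C\epsilon\,(e_g*I+e_g*e_g*I).$$

Let $m_T=\sup_{t\le T}e^{gt/2}I(t)$, which is finite. Then

$$m_T\le C|A|+C\epsilon\,(2/g+4/g^2)\,m_T .$$

Choose $\epsilon_0$ so that the coefficient of $m_T$ on the right is at most $\frac12$. This proves (11).

### Step 4. Convergence

Let $\mathcal R_i$ reset site $i$ and then average over conjugation by a Haar-random unitary $U$ on that site. For a history $\varrho$,

$$\varrho_\emptyset-\mathcal R_i\varrho=\int[U^*,U\varrho_\emptyset]\,dU .$$

Together with (12) and (13), this gives

$$\big|\operatorname{tr}\big(Oe^{t\mathcal L}(\varrho-\mathcal R_i\varrho)\big)\big|\le I_i(t)+K\gamma\,(e_g*I_i)(t).$$

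The same bound holds for averages of histories, and $\mathcal R_i$ preserves that class.

Apply all the $\mathcal R_i$ in turn to $\varrho=e^{s\mathcal L}(\rho\otimes|\Omega\rangle\langle\Omega|)$. The result is $\rho_0\otimes|\Omega\rangle\langle\Omega|$, where $\rho_0$ is maximally mixed. Telescoping and (11) give

$$\big|\operatorname{tr}O\big(\rho(t+s)-\rho_0(t)\big)\big|\le I(t)+K\gamma\,(e_g*I)(t)\le C|A|e^{-gt/2}$$

for all $\rho$ and all $s,t\ge0$.

With $A=\Lambda$, this shows that $\rho(t)$ converges to a limit $\rho_\infty$ independent of $\rho$. Comparing $s=0$ with $s\to\infty$ and taking the supremum over $O$ gives the stated bound, with $c=g/2$.

Finally, the whole lattice is irreducible, since a nontrivial conserved projection would contradict the uniqueness of the limit. If all temperatures agree, Theorem 1 therefore identifies $\rho_\infty$ as the restriction of the coupled KMS state. ∎

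## References

1. H. Araki, E. J. Woods, Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas, *J. Math. Phys.* 4 (1963).
2. V. Bach, J. Fröhlich, I. M. Sigal, Return to equilibrium, *J. Math. Phys.* 41 (2000).
3. O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer.
4. J. Dereziński, V. Jakšić, Return to equilibrium for Pauli–Fierz systems, *Ann. Henri Poincaré* 4 (2003).
5. J. Dereziński, V. Jakšić, C.-A. Pillet, Perturbation theory of W\*-dynamics, Liouvilleans and KMS-states, *Rev. Math. Phys.* 15 (2003).
6. W. De Roeck, A. Kupiainen, 'Return to equilibrium' for weakly coupled quantum systems: a simple polymer expansion, *Commun. Math. Phys.* 305 (2011); arXiv:1005.1080.
7. J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, Entropy production in nonlinear, thermally driven Hamiltonian systems, *J. Stat. Phys.* 95 (1999).
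8. J. Fröhlich, M. Merkli, Another return of "return to equilibrium", *Commun. Math. Phys.* 251 (2004).
9. R. Høegh-Krohn, Asymptotic fields in some models of quantum field theory I, *J. Math. Phys.* 9 (1968).
10. V. Jakšić, C.-A. Pillet, On a model for quantum friction III: ergodic properties of the spin-boson system, *Commun. Math. Phys.* 178 (1996).
11. M. Könenberg, M. Merkli, H. Song, Ergodicity of the spin-boson model for arbitrary coupling strength, *Commun. Math. Phys.* 336 (2015); arXiv:1403.3634.
12. M. Merkli, M. Mück, I. M. Sigal, Theory of non-equilibrium stationary states as a theory of resonances, *Ann. Henri Poincaré* 8 (2007).
13. J. S. Møller, Fully coupled Pauli–Fierz systems at zero and positive temperature, arXiv:1210.7500.
14. C. Rouzé, D. Stilck França, Rapid mixing of Gibbs samplers via quantum Dobrushin–Shlosman conditions, arXiv:2610.03578.
15. S. Slezak, M. Scandi, D. Stilck França, Á. M. Alhambra, C. Rouzé, Polynomial-time thermalization and Gibbs sampling from system-bath couplings, arXiv:2601.16154.
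16. Y. Tanimura, R. Kubo, Time evolution of a quantum system in contact with a nearly Gaussian–Markoffian noise bath, *J. Phys. Soc. Jpn.* 58 (1989).
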